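\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}\allowdisplaybreaks
\def\R{\mathbb{R}}
\def\I{{\rm i}}
\def\cP{\mathcal{P}}

\begin{document}

\title{\bf\Large Global well-posedness for quadratic derivative Schr\"odinger equations of arbitrary signature with small data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove small data global well-posedness and scattering for elliptic and non-elliptic derivative Schr\"odinger equations and systems with quadratic nonlinearities in dimensions $n\ge3$. For a scalar equation in 3D, the only condition on the nonlinearity is that the term $|u|^2$ is absent. For $n\ge4$ every quadratic term is allowed. No energy structure is assumed, and the data belong to the unweighted Besov space $B^{n+1}_{1,1}$. If $|u|^2$ is present in 3D, we show that data of size $\delta$ give solutions up to time $\exp(c\delta^{-2})$. The proof represents the nonlinear solution as an absolutely convergent superposition of complex Gaussians.
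\end{abstract}

\section{Introduction}

The subject of this paper is the global behavior of small solutions of the system
\begin{align}\label{eq}
\I\partial_tu_j+\mu_j\Delta_\pm u_j=F_j(u,\bar u,\nabla u,\nabla\bar u),\quad u_j(0)=\varphi_j,\quad j=1,\dots,N,
\end{align}
on $\R\times\R^n$, $n\ge3$. The $\mu_j$ are nonzero real numbers, and $\Delta_\pm=\sum_{l=1}^n\varepsilon_l\partial_{x_l}^2$ with arbitrary signs $\varepsilon_l=\pm1$. The nonlinearities are power series which may start with quadratic terms:
\begin{align}\label{F}
F_j(z)=\sum_{|\beta|\ge2}c_{j\beta}z^\beta,\qquad |c_{j\beta}|\le C^{|\beta|}.
\end{align}
The basic case is the scalar equation $\I u_t+\Delta_\pm u=F$, with terms such as $u^2$, $\bar u^2$, $\bar u\,\partial_{x_1}u$ or $|\nabla u|^2$. Systems of this type include the model of second harmonic generation
\begin{align}\label{shg}
\I\partial_tu_1+\Delta_\pm u_1=\bar u_1u_2,\qquad \I\partial_tu_2+\mu\Delta_\pm u_2=u_1^2,
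\end{align}
and the following system for three vector fields, which comes from the laser--plasma model of Colin and Colin \cite{CC}:
\begin{align}\label{cc}
\begin{aligned}
&(\I\partial_t+\mu_1\Delta)u=-(\nabla\cdot w)v,\qquad
(\I\partial_t+\mu_2\Delta)v=-(\nabla\cdot\bar w)u,\\
&(\I\partial_t+\mu_3\Delta)w=\nabla(u\cdot\bar v).
\end{aligned}
\end{align}

For $\Delta_\pm=\Delta$, the decay arguments of Strauss \cite{St} and of Klainerman and Ponce \cite{KP} apply to quadratic terms in high dimensions. They do not reach $n=3$, where $2$ is the Strauss exponent and the form of the nonlinearity matters. Hayashi, Miao and Naumkin \cite{HMN} obtained global solutions for $n\ge3$ when each quadratic term contains a derivative. The terms $u^2$ and $\bar u^2$ in 3D were treated by Hayashi and Naumkin \cite{HN}, by Hayashi, Mizumachi and Naumkin \cite{HMzN}, and by Germain, Masmoudi and Shatah \cite{GMS}. For $|u|^2$, Ginibre and Hayashi \cite{GH} proved almost global existence. X.~Wang \cite{XW} obtained global solutions after inserting a small power of a derivative at low frequencies, and Su \cite{Su} extended this to systems. These results assume that the data decay away from the origin. Recently Bejenaru, Borges and Chan \cite{BBC} reached the critical Sobolev space for a 3D quadratic equation without derivatives.

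For general signature, the local theory is due to Kenig, Ponce and Vega \cite{KPV93,KPV98}. Quadratic derivative terms call for some spatial summability of the data even locally in time. Translation invariant conditions of this kind were used by Bejenaru and Tataru \cite{BT} and by Marzuola, Metcalfe and Tataru \cite{MMT}. Global results for small data were obtained by Wang, Han and Huang \cite{WHH}, by B.~Wang \cite{BW} and, for quasilinear equations, by Ifrim, Pineau and Tataru \cite{IPT}. All three works require the nonlinearity to be at least cubic. To our knowledge, the non-elliptic quadratic problem has remained open in 3D, even for $F=u^2$ or $F=\bar u\,\partial_{x_1}u$ and Schwartz data. One difficulty is the size of the resonant set. Let $Q(\xi)=\sum\varepsilon_l\xi_l^2$. The space-time resonances of $u^2$ and $\bar u^2$, in the sense of \cite{GMS}, occur at the input frequencies $(\eta,\eta)$ with $Q(\eta)=0$. This set is a point in the elliptic case and an unbounded cone otherwise.

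We solve this problem for every signature, every $n\ge3$ and every nonlinearity \eqref{F}, with one exception in 3D. To describe it, we assign the coefficient $\mu_j$ to $u_j$ and the coefficient $-\mu_j$ to $\bar u_j$.
\begin{itemize}
\item[(N)] No $F_j$ contains a quadratic monomial $vw$ without derivatives, $v,w\in\{u_1,\bar u_1,\dots,u_N,\bar u_N\}$, in which the coefficients of $v$ and $w$ add up to zero.
\end{itemize}
For a scalar equation, (N) says only that the coefficient of $|u|^2$ in $F$ vanishes. It holds for \eqref{shg} if $\mu\ne1$, and it always holds for \eqref{cc}. If (N) fails in 3D, we prove almost global existence and make no claim about global existence. Our results also appear to be new in the elliptic case, since they allow any combination of the admissible terms and use no weights.

\subsection{Notation}

Throughout, $r\ge n+1$ is fixed. The constants in $\lesssim$ and $\sim$ may depend on $n$, $r$, $N$, the $\mu_j$, the $F_j$ and the exponents in the estimate at hand. We put $\hat f(\eta)=\int e^{-\I x\cdot\eta}f\,dx$, $E={\rm diag}(\varepsilon_1,\dots,\varepsilon_n)$ and
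$$
S_\mu(t)=e^{\I t\mu\Delta_\pm},\qquad \mathscr A_\mu f(t)=\int_0^tS_\mu(t-\tau)f(\tau)\,d\tau .
$$
If $f=\sum_{j\ge0}P_jf$ is the inhomogeneous Littlewood--Paley decomposition, then $\|f\|_{B^r_{1,1}}=\sum_j2^{jr}\|P_jf\|_1$.

Let $\cP$ be the set of all $p=(\zeta,y,\xi)$ with $y,\xi\in\R^n$ and $\zeta=a+\I b$, $a>0$, $b\in\R$. We define the Gaussian packet
\begin{align}\label{G}
G_p(x)=|\zeta|^{-n/2}e^{\I x\cdot\xi}\prod_{l=1}^n\exp\Big(-\frac{(x_l-y_l)^2}{4(a+\I\varepsilon_lb)}\Big).
\end{align}
Its width in frequency, its width in space and its frequency size are, respectively,
\begin{align}\label{widths}
\sigma=a^{-1/2},\qquad w=\sigma|\zeta|=(\sigma^{-2}+\sigma^2b^2)^{1/2},\qquad \rho=|\xi|+\sigma .
\end{align}
We normalize the packets as follows:
\begin{align}\label{normal}
d=\max(2,n/2),\qquad \gamma=n-d,\qquad s=r-\gamma\ge d+1,\qquad A_p=\sigma^{-\gamma}G_p .
\end{align}
Thus $(d,\gamma)=(2,1)$ for $n=3$, and $d=\gamma=n/2$ for $n\ge4$. We write $f\doteq g$ if $f=cg$, where $|c|=1$ and $c$ depends continuously on the parameters.

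For $n=3$ we divide $\cP$ into the blocks
$$
\cP_0=\{\rho\ge1\},\qquad \cP_k=\{2^{-k}\le\rho<2^{1-k}\},\quad k\ge1 .
$$
For $n\ge4$ we use the single block $\cP_0=\cP$. Given a sigma-finite measure space $(\Omega,\nu)$ and a measurable map $p:\Omega\to\cP$, we set
\begin{align}\label{env}
[\nu,p]=\sup_k\int_{\{p(\omega)\in\cP_k\}}\big(1+\rho(p(\omega))\big)^s\,d\nu(\omega).
\end{align}

\subsection{Main results}

Let $X_\mu$ consist of all $v\in C(\R,H^{r-n/2})$ which can be written as
\begin{align}\label{X}
v(t)=\int_\Omega\theta(t,\omega)\,S_\mu(t)A_{p(\omega)}\,d\nu(\omega),\qquad t\in\R,
\end{align}
with $\theta$ jointly measurable, $|\theta|\le1$ and $[\nu,p]<\infty$. The norm $\|v\|_{X_\mu}$ is the infimum of $[\nu,p]$ over all such representations. We put $X=X_{\mu_1}\times\dots\times X_{\mu_N}$, and we define $X(I)$ in the same way on a time interval $I$. Solutions of \eqref{eq} are understood in the sense of Duhamel's formula.

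\begin{thm}\label{t3}
Let $n=3$ and $r\ge4$, and assume {\rm(N)}. There are $\delta,C_0>0$ such that, for $\|\varphi\|_{B^r_{1,1}}\le\delta$, problem \eqref{eq} has exactly one global solution with $\|u\|_X\le C_0\delta$. The map $\varphi\mapsto u\in X$ is Lipschitz, and
\begin{align}\label{prop}
u\in (C\cap L^\infty)(\R,H^{r-n/2}),\quad u\in L^q_tL^\infty_x\ \ (1<q\le\infty),\quad \nabla u\in L^1_tL^\infty_x\cap L^\infty_{t,x}.
\end{align}
Moreover, $S_{\mu_j}(-t)u_j(t)$ converges in $H^{r-n/2}$ as $t\to\pm\infty$.
\end{thm}

\begin{thm}\label{t4}
Let $n\ge4$ and $r\ge n+1$. Then the conclusions of Theorem \ref{t3} hold for every nonlinearity \eqref{F}.
\end{thm}

In particular, both theorems apply to data which are small in $W^{n+2,1}$. The condition $r\ge n+1$ is equivalent to $B^r_{1,1}\subset W^{1,\infty}$. Below this index, the series \eqref{F} need not converge on small data. Without (N) we have the following result.

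\begin{thm}\label{talmost}
Let $n=3$ and $r\ge4$, and let $F$ be any nonlinearity \eqref{F}. There are $c,\delta_0>0$ such that, for $\|\varphi\|_{B^r_{1,1}}\le\delta\le\delta_0$, problem \eqref{eq} has a solution $u\in X([-T,T])\subset C([-T,T],H^{r-3/2})$ with $T=\exp(c\delta^{-2})$.
\end{thm}

\subsection{Strategy of the proof}

Consider first $F=u^2$ in 3D. The square of a free wave does not decay in $L^1$, so the $L^1\to L^\infty$ estimate cannot be iterated. However, the product of two packets is again a packet:
$$
G_{p_1}G_{p_2}=c\,G_p,\qquad |c|\le|\zeta_1+\zeta_2|^{-n/2}.
$$
Under $S_\mu(t)$ the parameter $\zeta$ becomes $\zeta+\I\mu t$. If the coefficients of the two waves do not add up to zero, then $c=O(|t|^{-n/2})$, and the Duhamel integral is an absolutely convergent superposition of free packets. These packets may focus at any time and place, which is why all $p\in\cP$ are admitted in \eqref{X}. We never use the oscillation of $c$, so neither the signature nor the resonant cone enters the estimates.

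The derivative in the nonlinearity is recovered because a fast packet overlaps a slow one for only a short time. This is a form of the local smoothing effect used in \cite{KPV93}. Here it reduces to a bound for a weighted length of an ellipse, see Lemma \ref{speed}.

If the two coefficients add up to zero, then $\zeta_1+\zeta_2$ is constant in time. In 3D such a pair can make a comparable contribution to every low frequency block. This is the reason for the supremum in \eqref{env}. A derivative on either factor allows us to sum over the blocks of the two inputs.

Gaussian expansions of free Schr\"odinger waves were used by Cordero, Nicola and Rodino \cite{CNR}, and by B.~Wang \cite{BW} to obtain time-global linear estimates for $\Delta_\pm$. We use the same explicit evolution of a Gaussian. Norms defined by absolutely convergent superpositions of packets go back to Feichtinger \cite{Fe}, and the product rule for Gaussians is classical, see e.g.\ \cite{Bo}. What we add is a space of packets of all complex widths which is closed under the nonlinear Duhamel iteration.

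\section{Linear estimates via Gaussian packets}

\begin{prop}\label{free}
{\rm(Free packets)} Let $p=(\zeta,y,\xi)\in\cP$ and $\mu\ne0$. Then
\begin{align}\label{flow}
S_\mu(t)A_p\doteq A_{(\zeta+\I\mu t,\ y+2\mu tE\xi,\ \xi)},\qquad \overline{A_p}=A_{(\bar\zeta,\,y,\,-\xi)} .
\end{align}
Both operations preserve $\sigma$ and $\rho$. For $1\le q\le\infty$,
\begin{align}\label{atomnorm}
\|A_p\|_{H^{r-n/2}}\lesssim\sigma^{n/2-\gamma}(1+\rho)^{r-n/2},\qquad
\|S_\mu(t)A_p\|_{L^q_tL^\infty_x}\lesssim\sigma^{d-2/q}.
\end{align}
\end{prop}
{\bf Proof.} The Gaussian integral gives
\begin{align}\label{FT}
\hat G_p(\eta)\doteq(4\pi)^{n/2}e^{-\I y\cdot(\eta-\xi)}\prod_{l=1}^ne^{-(a+\I\varepsilon_lb)(\eta_l-\xi_l)^2}.
\end{align}
Multiplying by $e^{-\I t\mu Q(\eta)}$ and expanding $Q$ around $\xi$, we obtain the first formula in \eqref{flow}. The second is clear from \eqref{G}. The bounds \eqref{atomnorm} follow from
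$$
|\hat A_p(\eta)|=(4\pi)^{n/2}\sigma^{-\gamma}e^{-|\eta-\xi|^2/\sigma^2},\qquad
\|S_\mu(t)A_p\|_\infty=\sigma^{-\gamma}|a+\I(b+\mu t)|^{-n/2}.\qquad\Box
$$

\begin{prop}\label{deriv}
{\rm(Derivatives)} Let $v\in X_\mu$ and $|\alpha|=e\le1$. There is a representation
\begin{align}\label{Xe}
\partial^\alpha v(t)=\int_\Omega\theta(t,\omega)\,\rho(p(\omega))^e\,S_\mu(t)A_{p(\omega)}\,d\nu(\omega)
\end{align}
with $|\theta|\le1$ and $[\nu,p]\lesssim\|v\|_{X_\mu}$.
\end{prop}
{\bf Proof.} Only $\partial^\alpha=\partial_{x_l}$ needs an argument. Put $z=(\eta_l-\xi_l)/\sigma$. By Cauchy's formula,
$$
\eta_l=\frac1{2\pi}\int_0^{2\pi}(\xi_l+\sigma e^{-\I\phi})\exp(ze^{\I\phi})\,d\phi .
$$
As $y$ and $\xi$ vary with $\zeta$ fixed, the linear part of the exponent in \eqref{FT} runs through all complex linear forms. Hence $\exp(ze^{\I\phi})\hat A_p=c\hat A_{p'}$ for some $p'=(\zeta,y',\xi')$, where $c$ and $p'$ are continuous in $(p,\phi)$. Comparing moduli, and completing the square in $-z^2+z\cos\phi$, we find $|c|\le e^{1/4}$ and $|\xi'-\xi|\le\sigma/2$. Therefore $\rho(p)/2\le\rho(p')\le2\rho(p)$, and
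$$
\partial_{x_l}A_p=\frac1{2\pi}\int_0^{2\pi}c'(p,\phi)\rho(p')A_{p'}\,d\phi,\qquad |c'|\le3 .
$$
We insert this in \eqref{X} and replace $\Omega$ by $\Omega\times[0,2\pi]$. The parameters $p$ and $p'$ lie in the same block or in adjacent blocks, so \eqref{env} increases by at most a constant factor. $\hfill\Box$

\medskip

The nonlinearity will be estimated in the space $Y$ of all functions
\begin{align}\label{Y}
f(t)=\int_\Omega\theta(t,\omega)A_{p(t,\omega)}\,d\nu(\omega)\qquad\text{for a.e. }t.
\end{align}
Here $\theta:\R\times\Omega\to\mathbb C$ and $p:\R\times\Omega\to\cP$ are measurable, and $[\,|\theta|\,dt\,d\nu,\,p\,]<\infty$. The infimum of the last quantity is $\|f\|_Y$.

\begin{prop}\label{linear}
$X_\mu$ and $Y$ are Banach spaces, and $\|\bar v\|_{X_{-\mu}}=\|v\|_{X_\mu}$. For $1<q\le\infty$,
\begin{align}
&\|v\|_{L^\infty_tH^{r-n/2}}+\|v\|_{L^q_tL^\infty_x}+\|\nabla v\|_{L^1_tL^\infty_x\cap L^\infty_{t,x}}\lesssim\|v\|_{X_\mu},\label{embX}\\
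&\|f\|_{L^1_tH^{r-n/2}}\lesssim\|f\|_Y,\label{embY}\\
&\|S_\mu(t)\varphi\|_{X_\mu}\lesssim\|\varphi\|_{B^r_{1,1}},\qquad \|\mathscr A_\mu f\|_{X_\mu}\le\|f\|_Y.\label{duh}
\end{align}
\end{prop}
{\bf Proof.} Summing a geometric series over the blocks, we have
\begin{align}\label{sum}
\int_\Omega\rho^\beta(1+\rho)^{s-\beta}\,d\nu\lesssim[\nu,p]
\end{align}
for $\beta>0$, and also for $\beta=0$ if $n\ge4$. We combine this with \eqref{atomnorm}. The choice $\beta=n/2-\gamma$ gives the two Sobolev bounds. It also shows that \eqref{X} and \eqref{Y} are Bochner integrals in $H^{r-n/2}$. The choice $\beta=d+e-2/q\le s$, applied to \eqref{Xe}, gives the other bounds in \eqref{embX}. For $e=1$ it includes $q=1$.

A finite or countable sum of functions is represented on the disjoint union of their measure spaces, and \eqref{env} is subadditive under such unions. This proves the triangle inequality. Together with \eqref{embX} and \eqref{embY}, it shows that absolutely convergent series converge, so both spaces are complete. The statement on $\bar v$ follows from \eqref{flow}.

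The first estimate in \eqref{duh} follows from Lemma \ref{data} in the Appendix. For the second, let $f$ be given by \eqref{Y}. By \eqref{flow}, $S_\mu(-\tau)A_{p(\tau,\omega)}\doteq A_{p'(\tau,\omega)}$ with $\rho(p')=\rho(p)$. Thus
$$
\mathscr A_\mu f(t)=\int_0^t\int_\Omega\theta'(\tau,\omega)S_\mu(t)A_{p'(\tau,\omega)}\,d\nu\,d\tau,\qquad|\theta'|=|\theta| .
$$
This has the form \eqref{X} on $\R\times\Omega$ with the measure $|\theta|\,d\tau\,d\nu$. Continuity in $t$ follows from \eqref{embY}. $\hfill\Box$

\section{Bilinear estimates for packets}

Let $p_j=(\zeta_j,y_j,\xi_j)\in\cP$, $j=1,2$. We write $\sigma_+$ and $\sigma_-$ for the maximum and minimum of $\sigma_1,\sigma_2$, and define $\rho_\pm$ in the same way. Put
$$
D=|\zeta_1+\zeta_2|,\qquad W=(w_1^2+w_2^2)^{1/2},\qquad \mathbf h=\frac{E(y_2-y_1)}{2W},\qquad h=|\mathbf h|,
$$
\begin{align}\label{eta}
\eta_1=\xi_1+\frac{b_1\sigma_1^2}{W}\,\mathbf h,\qquad \eta_2=\xi_2-\frac{b_2\sigma_2^2}{W}\,\mathbf h .
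\end{align}

\begin{prop}\label{product}
{\rm(Product formula)} We have $A_{p_1}A_{p_2}=\kappa A_p$, where $\kappa\in\mathbb C$ and $p=(\zeta,y,\xi)\in\cP$ are unique and continuous in $(p_1,p_2)$, and
\begin{align}\label{prod}
\frac1\zeta=\frac1{\zeta_1}+\frac1{\zeta_2},\qquad \sigma=\frac{\sigma_1\sigma_2D}W,\qquad \xi=\eta_1+\eta_2,\qquad |\kappa|=D^{\gamma-n/2}W^{-\gamma}e^{-h^2}.
\end{align}
In particular,
\begin{align}
&|\eta_j-\xi_j|\le h\sigma_j,\qquad \sigma\le\sigma_1+\sigma_2,\qquad \rho\le(1+h)(\rho_1+\rho_2),\label{rho}\\
&|\kappa|\le\sigma_-^{d-1}W^{-1}e^{-h^2}\le\sigma_-^de^{-h^2}.\label{kappa}
\end{align}
\end{prop}
{\bf Proof.} The function $G_{p_1}G_{p_2}$ is the exponential of a quadratic polynomial. Its quadratic part is that of a packet with $1/\zeta=1/\zeta_1+1/\zeta_2$. Hence it equals $cG_p$, where $y$ is the maximum point of its modulus and $\xi$ is the gradient of its phase at $y$. We have
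$$
|G_{p_j}(x)|=|\zeta_j|^{-n/2}e^{-|x-y_j|^2/(4w_j^2)},\qquad \nabla\arg G_{p_j}(x)=\xi_j+\frac{b_j}{2|\zeta_j|^2}E(x-y_j).
$$
It follows that $y=(w_2^2y_1+w_1^2y_2)/W^2$ and $w=w_1w_2/W$, and that the maximum of the modulus is $|\zeta_1\zeta_2|^{-n/2}e^{-h^2}$. The two phase gradients at $y$ are $\eta_1$ and $\eta_2$. Since $|\zeta|=|\zeta_1\zeta_2|/D$ and $\sigma=w/|\zeta|$, we obtain the formula for $\sigma$, and $|c|=D^{-n/2}e^{-h^2}$. Finally $\kappa=c\,(\sigma/(\sigma_1\sigma_2))^\gamma$, which proves \eqref{prod}.

The bounds \eqref{rho} follow from $|b_j|\sigma_j\le W$ and $D\le w_1/\sigma_1+w_2/\sigma_2$. The bounds \eqref{kappa} follow from $D\ge\sigma_-^{-2}$, $W\ge\sigma_-^{-1}$ and $1\le\gamma\le n/2$. $\hfill\Box$

\medskip

Now let the packets move. Fix $m_1,m_2\in\{\pm\mu_1,\dots,\pm\mu_N\}$, and replace $p_j$ by
$$
p_j(t)=(\zeta_j+\I m_jt,\ y_j+2m_jtE\xi_j,\ \xi_j).
$$
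Then $\sigma_j$, $\rho_j$ and $\xi_j$ are constant, while $D,W,\mathbf h,\eta_j,\kappa,\sigma,\xi,\rho$ are functions of $t$. Put
$$
\Sigma=(m_1^2\sigma_1^2+m_2^2\sigma_2^2)^{1/2}\sim\sigma_+,\qquad V=m_2\xi_2-m_1\xi_1 .
$$
By \eqref{widths}, there are $t_0\in\R$ and $W_0\ge\sigma_-^{-1}$ such that
\begin{align}\label{W}
W(t)^2=W_0^2+\Sigma^2(t-t_0)^2 .
\end{align}
We measure the relative speed of the two waves in the region where they overlap by
\begin{align}\label{R}
R=\big(|U|^2+\Sigma^2W_0^2/W^2\big)^{1/2},\qquad U=m_2\eta_2-m_1\eta_1 .
\end{align}
All the estimates below are uniform in $p_1$ and $p_2$.

\begin{lem}\label{speed}
For $M\ge0$ and $\lambda>0$ we have
\begin{align}
&\int_\R R\,(1+h)^Me^{-h^2}\,\frac{dt}W\lesssim1,\label{sp1}\\
&\int_{\{\lambda\le R\le3\lambda\}}e^{-h^2}\,\frac{dt}W\lesssim\frac1{\Sigma+|V|},\label{sp2}\\
&\rho\lesssim R+(1+h)\rho_- .\label{sp3}
\end{align}
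The constant in \eqref{sp2} is independent of $\lambda$.
\end{lem}
{\bf Proof.} Differentiation in $t$ gives $(W\mathbf h)'=V$ and $WW'=m_1b_1\sigma_1^2+m_2b_2\sigma_2^2$. By \eqref{eta},
\begin{align}\label{U}
U=V-W'\mathbf h=W\mathbf h' .
\end{align}
Write $\Sigma(t-t_0)=W_0\tan\phi$ with $|\phi|<\pi/2$. Then $W=W_0/\cos\phi$, and
\begin{align}\label{ellipse}
\mathbf h=\mathbf h(t_0)\cos\phi+\frac V\Sigma\sin\phi,\qquad \frac{dt}W=\frac{d\phi}{\Sigma\cos\phi},\qquad R=\Sigma\cos\phi\,\big(1+|\partial_\phi\mathbf h|^2\big)^{1/2}.
\end{align}
Hence the left side of \eqref{sp1} is bounded by a constant times
$$
\pi+\sum_{l=1}^n\int_{-\pi/2}^{\pi/2}e^{-\mathbf h_l^2/2}\,|\partial_\phi\mathbf h_l|\,d\phi .
$$
For each $l$, the interval splits into at most two intervals on which the coordinate $\mathbf h_l$ is monotone. Changing variables on each of them proves \eqref{sp1}.

By \eqref{ellipse}, the number $L=(1+h^2+|\partial_\phi\mathbf h|^2)^{1/2}$ does not depend on $\phi$. Clearly
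$$
\frac L{1+h}\le\big(1+|\partial_\phi\mathbf h|^2\big)^{1/2}\le L .
$$
Write $\tan\phi=\sinh z$, so that $\cos\phi=1/\cosh z$ and $\Sigma\,dt/W=dz$. If $\lambda\le R\le3\lambda$ and $h\le\ell$, then
$$
\frac{\Sigma L}{3\lambda(1+\ell)}\le\cosh z\le\frac{\Sigma L}\lambda .
$$
Since $e^{|z|}/2\le\cosh z\le e^{|z|}$, the set of these $z$ has measure at most $2\log(6+6\ell)$. Summing over the sets $\{\ell-1\le h<\ell\}$, $\ell=1,2,\dots$, we get
\begin{align}\label{logtime}
\int_{\{\lambda\le R\le3\lambda\}}\Sigma\,(1+h)e^{-h^2}\,\frac{dt}W\lesssim1 .
\end{align}
By \eqref{U} and $|W'|\le\Sigma$, we have $\Sigma+|V|\le R+\Sigma(1+h)$. So \eqref{sp2} follows from \eqref{sp1} and \eqref{logtime}.

For \eqref{sp3} we may assume that $\rho_2=\rho_-$. Since $m_1\eta_1=m_2\eta_2-U$, \eqref{prod} and \eqref{rho} give
$$
|\xi|\lesssim|U|+|\eta_2|\le R+(1+h)\rho_- .
$$
Next, $D(t)\le D(t_0)+|m_1+m_2|\,|t-t_0|$ and $\sigma(t_0)\lesssim\Sigma$. Hence, by \eqref{prod} and \eqref{W},
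$$
\sigma(t)\lesssim\sigma(t_0)\frac{W_0}W+\frac{\sigma_1\sigma_2}\Sigma\lesssim R+\sigma_- .
$$
As $\sigma_-\le\rho_-$, this proves \eqref{sp3}. $\hfill\Box$

\begin{prop}\label{inter}
{\rm(Interaction estimates)} Let $M\ge0$.
\begin{itemize}
\item[\rm(1)] If $n\ge4$ or $m_1+m_2\ne0$, then
\begin{align}\label{i1}
\int_\R|\kappa|(1+h)^M\,dt\lesssim\rho_-^{d-2}.
\end{align}
\item[\rm(2)] In all cases,
\begin{align}\label{i2}
\int_\R\rho\,|\kappa|(1+h)^M\,dt\lesssim\rho_-^{d-1}.
\end{align}
\item[\rm(3)] If $n=3$ and $m_1+m_2\ne0$, then
\begin{align}\label{i3}
\int_\R(\rho_+/\rho)^{1/2}|\kappa|\,dt\lesssim1 .
\end{align}
\item[\rm(4)] If $n=3$ and $m_1+m_2=0$, then
\begin{align}\label{i4}
\sup_{\lambda>0}\int_{\{\lambda\le\rho\le2\lambda\}}|\kappa|\,dt\lesssim\frac{\rho_-}{\rho_+}.
\end{align}
\end{itemize}
\end{prop}
{\bf Proof.} In every case, \eqref{kappa} and \eqref{sp1} give
\begin{align}\label{Rk}
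\int_\R R\,|\kappa|(1+h)^M\,dt\lesssim\sigma_-^{d-1}.
\end{align}
By \eqref{sp3} and \eqref{Rk}, \eqref{i2} holds whenever \eqref{i1} holds for all $M$.

{\it Case 1: $n\ge4$.} Here $|\kappa|=W^{-d}e^{-h^2}$. By \eqref{W},
$$
\int_\R W^{-d}\,dt\lesssim W_0^{1-d}\Sigma^{-1}\lesssim\sigma_-^{d-2},
$$
which gives \eqref{i1}.

{\it Case 2: $n=3$ and $m_1+m_2\ne0$.} Here $D\gtrsim\sigma_-^{-2}+|t-t_1|$ for some $t_1\in\R$. By \eqref{prod},
\begin{align}\label{CK}
\int_\R\frac{\sigma_+}\sigma\,|\kappa|(1+h)^M\,dt\lesssim\frac1{\sigma_-}\int_\R D^{-3/2}\,dt\lesssim1 .
\end{align}
Since $\sigma\le2\sigma_+$, this gives \eqref{i1}. The linear map $(\eta_1,\eta_2)\mapsto(\xi,U)$ is invertible, because $m_1+m_2\ne0$. Together with \eqref{rho}, this yields $\rho_+\lesssim\rho+R+(1+h)\sigma_+$. Using $\rho\ge\sigma$, we get
$$
\Big(\frac{\rho_+}\rho\Big)^{1/2}\lesssim1+\Big(\frac R\sigma\Big)^{1/2}+\Big(\frac{(1+h)\sigma_+}\sigma\Big)^{1/2}\lesssim\frac R{\sigma_+}+(1+h)\frac{\sigma_+}\sigma .
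$$
Now \eqref{i3} follows from \eqref{Rk} and \eqref{CK}.

{\it Case 3: $n=3$ and $m_1+m_2=0$.} Here $U=-m_1\xi$. Also $D$ is constant, so $\sigma=\sigma(t_0)W_0/W$. The equation $W'(t_0)=0$ says that $b_1/a_1=b_2/a_2$ at time $t_0$. At that time $\zeta_1$, $\zeta_2$ and $\zeta$ therefore have the same argument, and \eqref{prod} gives
$$
\sigma(t_0)^2=\sigma_1^2+\sigma_2^2=\Sigma^2/m_1^2 .
$$
Consequently
$$
R=|m_1|\,(|\xi|^2+\sigma^2)^{1/2},\qquad\text{so that}\qquad |m_1|\rho/\sqrt2\le R\le|m_1|\rho .
$$
Thus \eqref{i2} follows from \eqref{Rk}. By \eqref{kappa} and \eqref{sp2}, the left side of \eqref{i4} is $\lesssim\sigma_-/(\Sigma+|V|)$. The definition of $V$ shows that $\rho_+\lesssim\rho_-+\Sigma+|V|$. Hence
$$
\frac{\sigma_-\rho_+}{\Sigma+|V|}\lesssim\frac{\sigma_-}\Sigma\,\rho_-+\sigma_-\lesssim\rho_- ,
$$
which proves \eqref{i4}. $\hfill\Box$

\section{Proof of Theorems \ref{t3} and \ref{t4}}

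Let $v_j\in X_{m_j}$, where $m_j\in\{\pm\mu_1,\dots,\pm\mu_N\}$, and let $|\alpha_j|=e_j\le1$, $j=1,\dots,J$. We represent $\partial^{\alpha_j}v_j$ as in \eqref{Xe}, with a measure $\nu_j$ and a map $p_j$. By \eqref{atomnorm} and \eqref{sum}, these integrals converge absolutely at every $(t,x)$. Proposition \ref{product} gives
$$
A_{p_1(t)}\cdots A_{p_J(t)}=\kappa(t)A_{p(t)},
$$
where $\kappa(t)$ and $p(t)$ are continuous in all the parameters and do not depend on the order of the factors. Therefore
\begin{align}\label{multi}
\prod_{j=1}^J\partial^{\alpha_j}v_j(t)=\int\theta\,\Big(\prod_{j=1}^J\rho_j^{e_j}\Big)\kappa(t)A_{p(t)}\,d\nu_1\cdots d\nu_J,\qquad|\theta|\le1 .
\end{align}
We estimate the $Y$ norm by means of this representation. As before, $\rho$ stands for $\rho(p(t))$.

\begin{lem}\label{quad}
Suppose that $n\ge4$, or $m_1+m_2\ne0$, or $e_1+e_2\ge1$. Then
$$
\|\partial^{\alpha_1}v_1\,\partial^{\alpha_2}v_2\|_Y\lesssim\|v_1\|_{X_{m_1}}\|v_2\|_{X_{m_2}} .
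$$
\end{lem}
{\bf Proof.} By symmetry, we need only treat the part of \eqref{multi} where $\rho_1\ge\rho_2$. Let $K(k,k_1,k_2)$ be the supremum of
\begin{align}\label{K}
\frac{\rho_1^{e_1}\rho_2^{e_2}}{(1+\rho_1)^s(1+\rho_2)^s}\int_{\{p(t)\in\cP_k\}}(1+\rho)^s|\kappa|\,dt
\end{align}
over all $p_1\in\cP_{k_1}$ and $p_2\in\cP_{k_2}$ with $\rho_1\ge\rho_2$. Such pairs have $k_1\le k_2$. By \eqref{env}, it is enough to show that
\begin{align}\label{schur}
\sup_k\sum_{0\le k_1\le k_2}K(k,k_1,k_2)<\infty .
\end{align}
We shall use $\rho\le2(1+h)\rho_1$ and $\rho_j^{e_j}\le1+\rho_j$.

{\bf Step 1.} Let $n\ge4$, so that there is only one block. We have
$$
(1+\rho)^s\lesssim(1+\rho)(1+h)^{s-1}(1+\rho_1)^{s-1}.
$$
By \eqref{i1} and \eqref{i2}, the quantity \eqref{K} is $\lesssim(1+\rho_2)^{d-s}\le1$.

In the remaining steps $n=3$. Then $d=2$, $s\ge3$ and $\min(\rho_j,1)\sim2^{-k_j}$.

{\bf Step 2.} Let $k=0$. For $\rho\ge1$ we have $(1+\rho)^s\lesssim\rho\,(1+h)^{s-1}\rho_1^{s-1}$. By \eqref{i2}, the quantity \eqref{K} is
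$$
\lesssim\rho_1^{s-1}(1+\rho_1)^{1-s}\,\rho_2(1+\rho_2)^{1-s}.
$$
Hence, for all $m_j$ and $e_j$,
\begin{align}\label{K0}
K(0,k_1,k_2)\lesssim2^{-k_1-k_2}.
\end{align}

{\bf Step 3.} Let $k\ge1$ and $m_1+m_2\ne0$. In the integral in \eqref{K} we have $\rho\sim2^{-k}$. So \eqref{i3} and \eqref{i2} give
$$
K(k,k_1,k_2)\lesssim\min\big(2^{-(k-k_1)/2},\,2^{-(k_2-k)}\big).
$$
Put $i_1=k-k_1$ and $i_2=k_2-k$. Since $i_1+i_2\ge0$, we have $\max(i_1,i_2)=\max(|i_1|,|i_2|)$. The bound is therefore at most $2^{-\max(|i_1|,|i_2|)/2}$, which is summable uniformly in $k$.

{\bf Step 4.} Let $k\ge1$, $m_1+m_2=0$ and $e_1+e_2\ge1$. Then $\rho_1^{e_1}\rho_2^{e_2}\le\rho_1(1+\rho_2)$. By \eqref{i4}, the quantity \eqref{K} is $\lesssim\rho_2(1+\rho_2)^{1-s}\lesssim2^{-k_2}$. This is summable over $0\le k_1\le k_2$, and \eqref{schur} is proved. $\hfill\Box$

\begin{lem}\label{higher}
There is a constant $C$ such that, for all $J\ge3$,
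$$
\Big\|\prod_{j=1}^J\partial^{\alpha_j}v_j\Big\|_Y\le C^J\prod_{j=1}^J\|v_j\|_{X_{m_j}} .
$$
\end{lem}
{\bf Proof.} By \eqref{multi} and \eqref{sum} with $\beta=1/2$, it is enough to prove that
\begin{align}\label{goal}
\prod_{j=1}^J(1+\rho_j)\int_\R(1+\rho)^s|\kappa|\,dt\le C^J\prod_{j=1}^J\min(\rho_j,1)^{1/2}(1+\rho_j)^s .
\end{align}
We may assume that $\rho_1\ge\rho_2\ge\dots\ge\rho_J$. Let $\kappa_jA_{p^{(j)}}$ be the product of the first $j$ packets at time $t$, and put $\varrho_j=\rho(p^{(j)})$. Let $h_j$ be the value of $h$ in the multiplication by the $j$-th packet. By \eqref{rho} and \eqref{kappa}, for $j\ge3$,
$$
\varrho_j\le(1+h_j)(\varrho_{j-1}+\rho_j),\qquad |\kappa_j|\le|\kappa_{j-1}|\min(\varrho_{j-1},\rho_j)^de^{-h_j^2}.
$$
Let $\psi(x)=(1+\rho_3+x)(1+\rho_1+x)^{s-1}$. Since $\rho_j\le\rho_3\le\rho_1$ for $j\ge3$, we have $\psi(\varrho_j)\le2^s(1+h_j)^s\psi(\varrho_{j-1})$. It follows that
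$$
(1+\rho)^s|\kappa|\le\psi(\varrho_J)|\kappa_J|\le C^J\psi(\varrho_2)|\kappa_2|\min(\varrho_2,\rho_3)^d\prod_{j\ge4}\rho_j^d .
$$
Furthermore, $\varrho_2\le2(1+h_2)\rho_1$ and
$$
(1+\rho_3+\varrho_2)\min(\varrho_2,\rho_3)^d\le2\varrho_2\,\rho_3^{d-1}(1+\rho_3).
$$
We apply \eqref{i2} to the first two packets and obtain
$$
\int_\R(1+\rho)^s|\kappa|\,dt\le C^J(1+\rho_1)^{s-1}\rho_2^{d-1}\rho_3^{d-1}(1+\rho_3)\prod_{j\ge4}\rho_j^d .
$$
Since $d\ge2$ and $s\ge d+1$, the left side of \eqref{goal} is at most
$$
C^J\prod_{j\ge1}(1+\rho_j)^s\prod_{j\ge2}\min(\rho_j,1).
$$
Finally $\min(\rho_2,1)\le\min(\rho_1,1)^{1/2}\min(\rho_2,1)^{1/2}$, and \eqref{goal} follows. $\hfill\Box$

\medskip

{\bf Proof of Theorems \ref{t3} and \ref{t4}.} Define the map $\mathscr T$ by
\begin{align}\label{T}
(\mathscr Tu)_j=S_{\mu_j}(t)\varphi_j-\I\mathscr A_{\mu_j}F_j(u,\bar u,\nabla u,\nabla\bar u).
\end{align}
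Recall that $u_j\in X_{\mu_j}$ implies $\bar u_j\in X_{-\mu_j}$. Under the hypotheses of either theorem, Lemma \ref{quad} applies to every quadratic monomial of $F$. Lemma \ref{higher} applies to all the other monomials, and there are at most $(2N(n+1))^J$ monomials of degree $J$. Thus the series \eqref{F} converges in $Y$ when $\|u\|_X$ is small. By \eqref{embX} it also converges uniformly, and by \eqref{embY} the two sums agree.

Write $F[u]$ for this sum. For $\epsilon$ small and $\|u\|_X,\|v\|_X\le\epsilon$, telescoping each monomial gives
\begin{align}\label{lip}
\|F[u]-F[v]\|_Y\le\sum_{J\ge2}JC^J\epsilon^{J-1}\|u-v\|_X\le C_1\epsilon\|u-v\|_X .
\end{align}
By \eqref{duh}, $\|\mathscr T0\|_X\le C_2\|\varphi\|_{B^r_{1,1}}$. Take $C_0=2C_2$, and take $\delta$ so small that \eqref{lip} holds for $\epsilon=C_0\delta$ and $C_1\epsilon\le1/2$. Then $\mathscr T$ is a contraction of the closed ball of radius $C_0\delta$ in $X$. This proves existence, uniqueness and Lipschitz dependence.

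The properties \eqref{prop} follow from \eqref{embX}. By \eqref{embY}, $F[u]\in L^1_tH^{r-n/2}$. Hence
$$
S_{\mu_j}(-t)u_j(t)=\varphi_j-\I\int_0^tS_{\mu_j}(-\tau)F_j[u](\tau)\,d\tau
$$
converges in $H^{r-n/2}$ as $t\to\pm\infty$. $\hfill\Box$

\section{Resonant nonlinearity in 3D}

Let $n=3$, $T\ge2$ and $I=[-T,T]$. The estimates above hold in $X_\mu(I)$ and $Y(I)$, with constants independent of $T$. It remains to estimate the monomials excluded by (N).

\begin{lem}\label{res}
If $m_1+m_2=0$, then
\begin{align}
\|v_1v_2\|_{Y(I)}&\lesssim\log T\,\|v_1\|_{X_{m_1}(I)}\|v_2\|_{X_{m_2}(I)},\label{r1}\\
\|(S_{m_1}(t)f)\,v_2\|_{Y(I)}&\lesssim\|f\|_{B^r_{1,1}}\|v_2\|_{X_{m_2}(I)}.\label{r2}
\end{align}
\end{lem}
{\bf Proof.} We follow the proof of Lemma \ref{quad}, with $e_1=e_2=0$ and $t\in I$. For $k=0$ we have \eqref{K0}. For $k\ge1$, we use \eqref{i4} and the bound $|\kappa|\le\rho_2^2$ from \eqref{kappa}. They give
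$$
K(k,k_1,k_2)\lesssim\min\big(2^{k_1-k_2},\,T4^{-k_2}\big).
$$
The sum over $k_1\le k_2\le\log_2T$ is $O(\log T)$. The remaining terms add up to at most $\sum_{k_2}(k_2+1)2^{-k_2}$. This proves \eqref{r1}.

By Lemma \ref{data}, $S_{m_1}(t)f$ is represented by packets in $\cP_0$ alone. In \eqref{r2} the smaller of the two block indices is therefore zero. Since $\sup_k\sum_{k_2}K(k,0,k_2)\lesssim1$, \eqref{r2} follows. $\hfill\Box$

\medskip

{\bf Proof of Theorem \ref{talmost}.} Let $u^0=(S_{\mu_j}(t)\varphi_j)_j$, and put $\mathscr Sv=\mathscr T(u^0+v)-u^0$, with $\mathscr T$ as in \eqref{T}. We apply Lemma \ref{res} to the monomials excluded by (N), and \eqref{lip} to the rest of $F$. If $\delta$ is small and $\|v\|,\|v'\|\le\delta$, with all norms taken in $X(I)$, we get
\begin{align*}
\|\mathscr Sv\|&\le C_3\big(\delta^2+\log T\,\|v\|^2\big),\\
\|\mathscr Sv-\mathscr Sv'\|&\le C_3\big(\delta+\log T\,(\|v\|+\|v'\|)\big)\|v-v'\|.
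\end{align*}
Let $c=(4C_3)^{-2}$ and $\log T=c\delta^{-2}$. For sufficiently small $\delta$, we have $T\ge2$, and $\mathscr S$ is a contraction of the ball $\{\|v\|\le2C_3\delta^2\}$. If $v$ is its fixed point, then $u=u^0+v$ solves \eqref{eq} on $I$. $\hfill\Box$

\appendix
\section{Gaussian expansion in Besov spaces}

\begin{lem}\label{data}
Every $f\in B^r_{1,1}$ has a representation $f=\int_\Omega\theta(\omega)A_{p(\omega)}\,d\nu(\omega)$ with
$$
|\theta|\le1,\qquad \rho(p(\omega))\ge1,\qquad \int_\Omega(1+\rho)^s\,d\nu\lesssim\|f\|_{B^r_{1,1}} .
$$
\end{lem}
{\bf Proof.} The Fourier transform of $P_jf$ is supported in $\{|\eta|\le2^{j+1}\}$. Choose $\chi\in C_c^\infty(\R^n)$ with $\chi(\eta)=e^{|\eta|^2}$ for $|\eta|\le2$, and define $g_j$ by $\hat g_j(\eta)=\chi(2^{-j}\eta)\widehat{P_jf}(\eta)$. By Young's inequality and scaling, $\|g_j\|_1\lesssim\|P_jf\|_1$. Moreover $P_jf=e^{4^{-j}\Delta}g_j$. The formula for the heat kernel now gives
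$$
P_jf=(4\pi)^{-n/2}\int_{\R^n}G_{(4^{-j},y,0)}\,g_j(y)\,dy=(4\pi)^{-n/2}2^{j\gamma}\int_{\R^n}A_{(4^{-j},y,0)}\,g_j(y)\,dy .
$$
These packets have $\rho=\sigma=2^j$. Let $\Omega=\{0,1,2,\dots\}\times\R^n$, with $d\nu=(4\pi)^{-n/2}2^{j\gamma}|g_j(y)|\,dy$ on the $j$-th copy of $\R^n$, and let $\theta$ be the phase of $g_j$. Since $s+\gamma=r$, the lemma follows. $\hfill\Box$

\end{document}
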